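# An explicit presentation of the Lie coalgebra of multiple polylogarithms

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Lie coalgebra of multiple polylogarithms of a field is defined by an inductive family of relations involving all one-parameter functional equations. We prove that over an algebraically closed field, in every weight, the relations parametrised by the projective line all follow from one explicit identity, the decomposition relation of Kupers, Rudenko and Sierra. We deduce homotopy invariance of their Goncharov Lie coalgebra over such fields, and show that it computes the motivic cohomology of $\overline{\mathbb Q}(t)$. We also prove that specialisation at any discrete valuation preserves the relations, and that in characteristic zero the construction with curves of arbitrary genus needs no properness hypothesis.

## 1. Introduction

All fields are infinite and all vector spaces are over $\mathbb Q$. For a Lie coalgebra $L$ graded by weight, $H^i(L)_n$ is the weight $n$ cohomology of $\Lambda^\bullet L$. We write $K_m^{(n)}$ for the rational Adams eigenspaces.

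### Previous results

Greenberg, Kaufman, Li and Zickert [GKLZ] define a Lie coalgebra on multiple polylogarithm symbols in general position. Its relations are the differences $\alpha(p)-\alpha(q)$, where $\alpha$ is a "proper" family over a curve whose cobracket vanishes modulo relations of lower weight. Their main theorem is that the cobracket respects these relations. In weight at most 4 they give a surjection from the model of Goncharov and Rudenko [GR]. They ask whether the explicit relations of that model suffice, and speculate that their coalgebra computes motivic cohomology.

Charlton, Matveiakin, Radchenko and Rudenko [CMRR] recast the construction using correlators, which span the same space as multiple polylogarithms. They use families over $\mathbb P^1$ and make no general position assumption. We write $\mathcal L^f(F)=\mathcal A(F)/\mathcal R(F)$ for their coalgebra. Its relations are still inductive.

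Kupers, Rudenko and Sierra [KRS1] construct the Goncharov Lie coalgebra $\mathcal G(F)$ from the homology of general linear groups, and present it explicitly. Aoki [A] shows that their *decomposition relations* alone present it. There is a surjection $\mathcal G(F)\to\mathcal L^f(F)$, and its injectivity says that the decomposition relations imply all the inductive ones. To my knowledge, the best results on this question are the following.

- For number fields, $\mathcal G(F)$ is the motivic Lie coalgebra [KRS2, Theorem A]. Together with the motivic realisation of [CMRR], this gives injectivity for fields algebraic over $\mathbb Q$. There are comparable results in transcendence degree one over a finite field [KRS2].
- In weight 2, Wojtkowiak showed that complex one-variable functional equations of the dilogarithm follow from the five-term relation [W], [Z].
- In weight 3, the algebraically closed case can be deduced from the comparison with $K$-theory in [KRS1, Theorem B].

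These results do not cover $\mathbb C$ in any weight $n\ge4$.

### New results

**Theorem A.** *Let $k$ be algebraically closed, of any characteristic. Then*
$$\mathcal G(F)\longrightarrow\mathcal L^f(F)$$
*is an isomorphism in all weights for $F=k$ and for $F=k(t)$. For an arbitrary field $F$, every element of $\mathcal R(F)$ vanishes in $\mathcal G(E)$ for some finite extension $E/F$.*

Let $\mathcal C(W)$ be the cofree graded Lie coalgebra on a space $W$ placed in weight 1.

**Theorem B.** *For $k$ algebraically closed there is an exact sequence*
$$0\to\mathcal G(k)\to\mathcal G(k(t))\to\mathcal C(\mathbb Q[k])\to0,\tag{1}$$
*and*
$$H^i(\mathcal G(k(t)))_n\cong H^i(\mathcal G(k))_n\oplus\bigoplus_{a\in k}H^{i-1}(\mathcal G(k))_{n-1}.\tag{2}$$
*For $F=\overline{\mathbb Q}(t)$ and all $1\le i\le n$, we have $H^i(\mathcal G(F))_n\cong K^{(n)}_{2n-i}(F)$.*

The last assertion is [KRS1, Conjecture A.b] for $\overline{\mathbb Q}(t)$. In characteristic zero, that conjecture was known in all weights only for fields algebraic over $\mathbb Q$.

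The next theorem describes functional equations in any number of variables. Here $\sigma_k$ is the symbol modulo products and constants (§2).

**Theorem C.** *Let $k$ be algebraically closed, $K=k(t_1,\dots,t_m)$, and $R\in\mathcal A_n(K)$.*

1. *$\sigma_k(R)=0$ if and only if $R$ equals a constant $c\in\mathcal A_n(k)$ in $\mathcal G_n(E)$ for some finite extension $E/K$.*
2. *$R\in\mathcal R_n(K)$ if and only if $R=0$ in $\mathcal G_n(E)$ for some finite extension $E/K$.*

The following answers a question in [CMRR, §2.3].

**Theorem D.** *For every discretely valued field $K$ with infinite residue field $\kappa$, specialisation descends to a morphism $\mathcal L^f(K)\to\mathcal L^f(\kappa)$.*

Finally, define $\mathcal L^c(F)$ like $\mathcal L^f(F)$, but allow curves of every genus, as [GKLZ] do. We impose neither properness nor general position.

**Theorem E.** *In characteristic zero, the cobracket descends to $\mathcal L^c(F)$, and (1) and (2) hold with $\mathcal L^c$ in place of $\mathcal G$. For $F=\overline{\mathbb Q}$ and $F=\overline{\mathbb Q}(t)$ we have $\mathcal G(F)\cong\mathcal L^c(F)$. For these two fields, $\mathcal L^c(F)$ therefore computes rational motivic cohomology.*

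**Scope.** We work rationally and with correlators, and make no claim about the integral groups of [GKLZ]. We do not prove $\mathcal G(F)\cong\mathcal L^f(F)$ for all fields. Section 7 shows that this would imply open cases of Beilinson–Soulé vanishing. Nor do we prove $\mathcal G(\mathbb C)\cong\mathcal L^c(\mathbb C)$, whose weight 2 part is the rigidity conjecture for the Bloch group.

The key step is the degree reduction of Proposition 4. It extends Wojtkowiak's induction on degree to all weights, in the spirit of Milnor's computation of $K^M_*(k(t))$.

## 2. Definitions and quoted results

### Correlators

Call a tuple *diagonal* if all its entries are equal. The space $\mathcal A_n(F)$ is generated by symbols $\langle x\rangle=\langle x_0,\dots,x_n\rangle$ with $x\in F^{n+1}$. They are invariant under cyclic permutation, under translation, and, for $n\ge2$, under scaling by $F^\times$. The remaining relations are
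$$\langle0,\dots,0\rangle=\langle1,0,\dots,0\rangle=0,\qquad \langle0,ab\rangle=\langle0,a\rangle+\langle0,b\rangle\quad(a,b\ne0).$$
Thus $\mathcal A_1(F)=F^\times\otimes\mathbb Q$. We write $\langle a,b\rangle=\log(a-b)$, with $\log0=0$. With indices taken modulo $n+1$, the cobracket is
$$\delta\langle x\rangle=\sum_{j=0}^n\sum_{i=1}^{n-1}\langle x_j,x_{j+1},\dots,x_{j+i}\rangle\wedge\langle x_j,x_{j+i+1},\dots,x_{j+n}\rangle.\tag{3}$$
Put $a\wedge b=a\otimes b-b\otimes a$, and let $\partial$ be the component of $\delta$ of weights $(n-1,1)$. Let $x^{(i)}$ be $x$ with $x_i$ omitted. For $n\ge2$,
$$\partial\langle x\rangle=\sum_{i=0}^n\big(\langle x^{(i)}\rangle-\langle x^{(i+1)}\rangle\big)\otimes\log(x_i-x_{i+1}).\tag{4}$$

Let $K$ have a discrete valuation $v$, with uniformiser $\pi$ and residue field $\kappa$. A tuple is *normalised* if it is integral and its reduction is not diagonal. Any non-diagonal tuple can be normalised by a translation and multiplication by a power of $\pi$. Reducing the result defines
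$$\mathrm{Sp}_v:\mathcal A(K)\to\mathcal A(\kappa).$$
In weights at least 2 this map does not depend on $\pi$. For a point $p$ of a curve we write $R(p)=\mathrm{Sp}_pR$.

Set $\mathcal R_1=0$. For $n\ge2$, let $\mathcal R_n(F)$ be spanned by the elements $R(0)-R(1)$, where $R\in\mathcal A_n(F(t))$ and $\delta R=0$ in $\Lambda^2\mathcal L^f(F(t))$. Here $\mathcal L^f=\mathcal A/\mathcal R$ is already defined in lower weights. Any two distinct points of $\mathbb P^1(F)$ may replace $0$ and $1$.

We use the following facts from [CMRR, §2].

- **(F1)** $\mathcal A(F)$ is a Lie coalgebra, and every $\mathrm{Sp}_v$ is a morphism of Lie coalgebras.
- **(F2)** $\mathcal L^f(F)$ is a Lie coalgebra, functorial in $F$. For $a\in\mathbb P^1(F)$, the map $R\mapsto R(a)$ descends to a retraction of $\mathcal L^f(F)\to\mathcal L^f(F(t))$.
- **(F3)** If $R\in\mathcal L_n^f(F(t))$ with $n\ge2$ and $\delta R=0$, then $R=R(0)$.

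Fact (F3) is the definition applied to the family $R(st)$ over $F(t)$.

### The decomposition relation

Consider the tensor algebra on *edges*, that is, unordered pairs of distinct labels. Put $J(a;\emptyset;b)=1$ and
$$J(s_0;s_1,\dots,s_m;s_{m+1})=\sum_{i=1}^mJ(s_0;s_1,\dots,\widehat{s_i},\dots,s_m;s_{m+1})\otimes\big(\{s_i,s_{i+1}\}-\{s_{i-1},s_i\}\big).$$
Let $S(s_0,\dots,s_n)$ be $J(*;s_1,\dots,s_n;s_0)$ with every edge containing $*$ set to zero. Write $S_n=S(0,\dots,n)$ and $S^{(i)}=S(0,\dots,\widehat i,\dots,n)$. Then $S_1=\{0,1\}$, and for $n\ge2$
$$S_n=\sum_{i=1}^{n-1}\big(S^{(i)}-S^{(i+1)}\big)\otimes\{i,i+1\}+S^{(n)}\otimes\{n,0\}.\tag{5}$$
This is the universal symbol of [KRS1]; see also [A, §2]. Expand it as
$$S_n=\sum_{T=(e_1,\dots,e_n)}\varepsilon_T\,e_1\otimes\dots\otimes e_n.$$
By (5), each $T$ that occurs is a spanning tree on $\{0,\dots,n\}$.

For an edge $e=\{i<j\}$ put $x_e=x_i-x_j$. For non-diagonal $x,y\in F^{n+1}$, the *decomposition relation* is
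$$\langle x\rangle-\langle y\rangle=\sideset{}{'}\sum_T\varepsilon_T\Big\langle0,\frac{x_{e_1}}{y_{e_1}},\dots,\frac{x_{e_n}}{y_{e_n}}\Big\rangle.\tag{D}$$
The prime means that trees with some $y_{e_i}=0$ are omitted. For $n=2$ this is the five-term relation. The *shuffle relations* say that $(x_1,\dots,x_n)\mapsto\langle x_0,x_1,\dots,x_n\rangle$ kills shuffle products of nonempty words.

By [KRS1, Theorem C.a], $\mathcal G_n(F)$ is generated by non-diagonal tuples, subject to translation invariance, cyclic symmetry, the shuffle relations and (D). Tuples with distinct entries span it, and their cobracket is (3) [KRS1, Theorem C.b and the sentence preceding it].

Set diagonal tuples equal to zero in $\mathcal G_n(F)$. The other relations of $\mathcal A_n(F)$ then hold there too. For $n=1$ they follow from (D). For $n\ge2$, the shuffle relations give $\langle a,b,\dots,b\rangle=0$, and then (D) with $x=\lambda y$ gives scaling invariance. Hence
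$$\mathcal G_n(F)=\mathcal A_n(F)/(\text{shuffle relations and (D)}),\qquad\mathcal G_1(F)=\mathcal A_1(F).$$

### The symbol

The space $\mathcal C_n(W)$ is $W^{\otimes n}$ modulo shuffle products, with
$$\delta[w_1|\cdots|w_n]=\sum_{0<i<n}[w_1|\cdots|w_i]\wedge[w_{i+1}|\cdots|w_n].$$
We use three standard facts, dual to facts about free Lie algebras.

- The map $\partial$, and hence $\delta$, is injective on $\mathcal C_n(W)$ for $n\ge2$.
- The cohomology of $\mathcal C(W)$ is $\mathbb Q$ in degree 0, $W$ in degree 1, and zero otherwise.
- For a positively graded Lie coalgebra $L$, each linear map $L_1\to W$ extends uniquely to a graded morphism $L\to\mathcal C(W)$.

The last fact gives the symbol $\sigma:\mathcal A(K)\to\mathcal C(K^\times\otimes\mathbb Q)$. For a subfield $F\subset K$, let $\sigma_F$ be its projection to $\mathcal C((K^\times/F^\times)\otimes\mathbb Q)$.

By uniqueness, these maps factor through every quotient Lie coalgebra of $\mathcal A(K)$ with the same weight 1 part. By uniqueness and (F1), the symbol of $\mathrm{Sp}_vR$ is obtained by applying $\mathrm{Sp}_v$ to each letter of $\sigma(R)$.

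We regard $\mathbb Q[F]$ as a subspace of $(F(t)^\times/F^\times)\otimes\mathbb Q$ via $[a]\mapsto\log(t-a)$.

## 3. Three preliminary lemmas

No novelty is claimed for this section. We give proofs because we need the statements for degenerate tuples.

**Lemma 1.** *For every tuple $x$,*
$$\sigma\langle x\rangle=\sum_T\varepsilon_T[\log x_{e_1}|\cdots|\log x_{e_n}].$$
*In particular, for $a_i\in F$ and $x,y\in F^{n+1}$,*
$$\sigma_F\langle t,a_1,\dots,a_n\rangle=[a_1|\cdots|a_n],\qquad\sigma_F\langle x-ty\rangle=\sideset{}{'}\sum_T\varepsilon_T\Big[\frac{x_{e_1}}{y_{e_1}}\Big|\cdots\Big|\frac{x_{e_n}}{y_{e_n}}\Big].\tag{6}$$

*Proof.* Write a dot for the shuffle product. We use the standard path composition and first-letter formulas (compare [G05]):
$$J(a;s_1,\dots,s_m;b)=\sum_{j=0}^mJ(a;s_1,\dots,s_j;c)\cdot J(c;s_{j+1},\dots,s_m;b),$$
$$J(a;s_1,\dots,s_m;b)=\sum_{j=1}^m\big(\{s_j,b\}-\{a,s_j\}\big)\otimes\big(J(a;s_1,\dots,s_{j-1};s_j)\cdot J(s_j;s_{j+1},\dots,s_m;b)\big).$$
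Both follow by induction on $m\ge1$ by comparing last letters, since removing a given last letter is a derivation of the shuffle product.

Apply the second formula to $S_n$ with $n\ge2$. Modulo shuffle products in the last $n-1$ letters, only $j=1$ and $j=n$ survive. The first formula gives $J(1;2,\dots,n;0)\equiv S^{(1)}-S^{(0)}$. Therefore
$$S_n\equiv\{0,1\}\otimes\big(S^{(1)}-S^{(0)}\big)+\{0,n\}\otimes S(n,1,\dots,n-1).$$
We have $\partial[w_1|\cdots|w_n]=[w_1|\cdots|w_{n-1}]\otimes w_n-[w_2|\cdots|w_n]\otimes w_1$. Together with (5), this gives
$$\partial S_n=\sum_{i=0}^{n-1}\big(S^{(i)}-S^{(i+1)}\big)\otimes\{i,i+1\}+\big(S^{(n)}-S(n,1,\dots,n-1)\big)\otimes\{n,0\}.$$
Substitute $e\mapsto\log x_e$. By induction on $n$, cyclic symmetry and (4), the right side becomes $\partial\sigma\langle x\rangle$. Injectivity of $\partial$ proves the formula.

For $\langle t,a_1,\dots,a_n\rangle$, only the last term of (5) has a nonconstant last letter. This gives the first half of (6) by induction. The second half is immediate. ∎

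**Lemma 2.** *Every $\mathrm{Sp}_v$ descends to a linear map $\mathcal G(K)\to\mathcal G(\kappa)$.*

*Proof.* We may assume $n\ge2$. The terms of a shuffle relation can be normalised simultaneously, so shuffle relations specialise to shuffle relations.

In (D) we may assume that $x$ and $y$ are normalised. For each tree $T$ that occurs, put $\mu(T)=\min_{e\in T}v(x_e/y_e)$. Since $T$ spans, it has an edge with $v(x_e)=0$. Hence $\mu(T)\le0$.

For an integer $\mu\le0$, define a map from edges to $\mathbb Q[\kappa]$ by
$$\phi_\mu(e)=\begin{cases}\big[\,\overline{\pi^{-\mu}x_e/y_e}\,\big]&\text{if }y_e\ne0\text{ and }v(x_e/y_e)\ge\mu,\\0&\text{otherwise.}\end{cases}$$
By the shuffle relations, there is a linear map $c:\mathcal C_n(\mathbb Q[\kappa])\to\mathcal G_n(\kappa)$ sending $[a_1|\cdots|a_n]$ to $\langle0,a_1,\dots,a_n\rangle$. The terms on the right of (D) with $\mu(T)=\mu$ specialise in total to $c(\phi_\mu S_n)$. Indeed, $\phi_\mu$ kills trees with $\mu(T)<\mu$, and trees with $\mu(T)>\mu$ contribute $\langle0,\dots,0\rangle=0$.

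Give $K(\tau)$ the Gauss valuation, whose residue field is $\kappa(\tau)$, and put $z=x-\pi^\mu\tau y$. Modulo $\kappa^\times$ we have $\mathrm{Sp}(\log z_e)=\phi_\mu(e)$. Lemma 1 gives
$$\phi_\mu S_n=\sigma_\kappa(\mathrm{Sp}\langle z\rangle).$$
If $\mu<0$, then $\mathrm{Sp}\langle z\rangle=\langle\bar y\rangle$, so this is zero. If $\mu=0$, then $\mathrm{Sp}\langle z\rangle=\langle\bar x-\tau\bar y\rangle$. By (6), $c(\phi_0S_n)$ is the right side of (D) for $(\bar x,\bar y)$, which equals $\langle\bar x\rangle-\langle\bar y\rangle$ in $\mathcal G_n(\kappa)$. ∎

**Lemma 3.** *The identity on generators induces a surjection of Lie coalgebras $\mathcal G(F)\to\mathcal L^f(F)$.*

*Proof.* We first note that
$$(\mathrm{Sp}_v\otimes v)\circ\partial=0\quad\text{on }\mathcal A_n(K),\ n\ge2.\tag{7}$$
To see this, take $x$ normalised in (4). If $\log(x_i-x_{i+1})$ has nonzero valuation, then $\bar x_i=\bar x_{i+1}$. In that case $x^{(i)}$ and $x^{(i+1)}$ have the same non-diagonal reduction, up to rotation, and the term vanishes.

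Put $L=\mathcal L^f(F)$. Let $P\subset\mathcal L^f(F(t))$ be the subcoalgebra spanned by tuples with entries in $F+Ft$. We claim that the kernel of $\sigma_F$ on $P$ is $L$. This is clear in weight 1. Assume it in weights below $n$, so that $Q=P/L$ embeds in $\mathcal C(\mathbb Q[F])$ in those weights.

Let $R\in P_n$ satisfy $\sigma_FR=0$. After subtracting a constant, we may assume $R(0)=0$. The image of $\delta R$ in $\Lambda^2Q$ vanishes, so $\delta R$ has a class
$$\omega\in(L\wedge P)/\Lambda^2L=L\otimes Q.$$
From $\delta^2R=0$ we get $(1\otimes\delta)\omega=0$, and hence $\omega\in L_{n-1}\otimes Q_1$. Thus
$$\delta R=\eta+\sum_{a\in F}c_a\wedge\log(t-a),\qquad\eta\in\Lambda^2L,\quad c_a\in L_{n-1}.$$
Equation (7) at $t=a$ gives $c_a=0$. Specialising at $0$ then gives $\eta=\delta(R(0))=0$. By (F3), $R=0$. This proves the claim.

Let $n\ge2$. A shuffle sum of symbols $\langle t,a_1,\dots,a_n\rangle$ is killed by $\sigma_F$, so it is constant. It vanishes at $t=\infty$, and hence at every $t=x_0$. So the shuffle relations hold in $L$. By (6), the element
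$$\langle x-ty\rangle-\sideset{}{'}\sum_T\varepsilon_T\langle t,x_{e_1}/y_{e_1},\dots,x_{e_n}/y_{e_n}\rangle$$
is also constant. Comparing its values at $0$ and $\infty$ gives (D).

The resulting map respects cobrackets, because it does so on tuples with distinct entries. ∎

In particular, the symbol is defined on $\mathcal G(F)$.

## 4. Degree reduction and Theorems A–C

**Proposition 4.** *If $k$ is algebraically closed, then $\mathcal G_n(k(t))$ is spanned by the image of $\mathcal G_n(k)$ and the elements $\langle t,a_1,\dots,a_n\rangle$ with $a_i\in k$.*

*Proof.* For $n=1$ this is factorisation of polynomials. Let $n\ge2$, and let $V_d$ be the span of tuples of polynomials of degree at most $d$. By scaling invariance, $\mathcal G_n(k(t))=\bigcup_dV_d$.

*Step 1. For $d\ge1$, the quotient $V_d/V_{d-1}$ is spanned by elements $\langle0,g_1,\dots,g_n\rangle$ with every $g_i$ monic of degree $d$.*

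Let $x$ be a tuple of polynomials of degree at most $d$, and let $y\in k^{n+1}$ be its coefficient of $t^d$. If $y$ is diagonal, a translation shows $\langle x\rangle\in V_{d-1}$. Otherwise apply (D) to $(x,y)$. We have $\langle y\rangle\in V_0$, and $x_e/y_e$ is monic of degree $d$ whenever $y_e\ne0$.

*Step 2. For $d\ge2$, these elements lie in $V_{d-1}$.*

Choose a root $a_i\in k$ of each $g_i$, and apply (D) to
$$x=(0,g_1,\dots,g_n),\qquad y=(0,t-a_1,\dots,t-a_n).$$
The ratios $x_e/y_e$ that occur are
$$\frac{g_i}{t-a_i}\qquad\text{and}\qquad\frac{g_i-g_j}{a_j-a_i}\quad(a_i\ne a_j).$$
The first is a polynomial of degree $d-1$. The second has degree at most $d-1$, because $g_i$ and $g_j$ are both monic of degree $d$. So the right side of (D) lies in $V_{d-1}$. Also $\langle y\rangle\in V_1\subset V_{d-1}$. Hence $\langle x\rangle\in V_{d-1}$.

It follows that $V_d=V_1$ for all $d\ge1$. Now apply Step 1 with $d=1$, and use $\langle0,t-a_1,\dots,t-a_n\rangle=\langle t,a_1,\dots,a_n\rangle$. ∎

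### Proof of Theorem B

The map $\mathcal G(k)\to\mathcal G(k(t))$ is injective by Lemma 2, and $\sigma_k$ kills its image. By the shuffle relations and (6),
$$[a_1|\cdots|a_n]\longmapsto\langle t,a_1,\dots,a_n\rangle$$
is a well-defined linear section of $\sigma_k:\mathcal G(k(t))\to\mathcal C(\mathbb Q[k])$. By Proposition 4, the image of this section and $\mathcal G(k)$ together span $\mathcal G(k(t))$. This proves (1).

Filter $\Lambda^\bullet\mathcal G(k(t))$ by the powers of the ideal generated by $\mathcal G(k)$. The filtration is finite in each weight and is preserved by the differential. By (1), its $p$-th graded piece is $\Lambda^p\mathcal G(k)\otimes\Lambda^\bullet\mathcal C(\mathbb Q[k])$, with differential $\pm1\otimes\delta$. This piece has cohomology $\Lambda^p\mathcal G(k)\otimes(\mathbb Q\oplus\mathbb Q[k])$. Consequently, the inclusion of the subcomplex
$$\Lambda^\bullet\mathcal G(k)\ \oplus\ \bigoplus_{a\in k}\Lambda^{\bullet-1}\mathcal G(k)\wedge\log(t-a)$$
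is a quasi-isomorphism on graded pieces. It is therefore a quasi-isomorphism, which proves (2).

For any field $L$, localisation in $K$-theory gives an exact sequence
$$0\to K_m^{(n)}(L)\to K_m^{(n)}(L(t))\to\bigoplus_PK_{m-1}^{(n-1)}(L[t]/P)\to0,\tag{8}$$
where $P$ runs over the monic irreducible polynomials. For $L=k$ it is split by multiplication by the classes of $t-a$.

For $k=\overline{\mathbb Q}$, taking the colimit of [KRS2, Theorem A] over number fields gives $H^i(\mathcal G(k))_n\cong K_{2n-i}^{(n)}(k)$ for all $i,n\ge0$. Comparing (2) with (8) proves the last assertion. ∎

### Proof of Theorem A

Weight 1 is clear. Let $n\ge2$, and let $R\in\mathcal A_n(k(t))$ satisfy $\delta R=0$ in $\Lambda^2\mathcal L^f(k(t))$. Then $\delta\sigma_kR=0$, so $\sigma_kR=0$. By (1), the class of $R$ in $\mathcal G_n(k(t))$ lies in $\mathcal G_n(k)$. By Lemma 2, $R(0)=R(1)$ in $\mathcal G_n(k)$. Thus $\mathcal R_n(k)$ vanishes in $\mathcal G_n(k)$, and the surjection of Lemma 3 is an isomorphism for $k$.

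The kernel of $\mathcal G(k(t))\to\mathcal L^f(k(t))$ is killed by $\sigma_k$, so it lies in $\mathcal G(k)$. But $\mathcal G(k)=\mathcal L^f(k)$ injects into $\mathcal L^f(k(t))$ by (F2). Hence the kernel is zero.

For arbitrary $F$, an element of $\mathcal R(F)$ vanishes in $\mathcal L^f(\overline F)=\mathcal G(\overline F)$. This vanishing uses finitely many defining relations of $\mathcal G(\overline F)$, and their arguments lie in a finite extension of $F$. ∎

### Proof of Theorem C

Since $\mathcal G$ commutes with increasing unions of fields, we may work in $\mathcal G(\overline K)$.

*Part 1.* The "if" direction holds because $(K^\times/k^\times)\otimes\mathbb Q$ injects into $(\overline K^\times/k^\times)\otimes\mathbb Q$.

For the converse we induct on $m$, the case $m=0$ being trivial. Put $K'=k(t_1,\dots,t_{m-1})$ and $R'=\mathrm{Sp}_{t_m=0}R\in\mathcal A_n(K')$. By (1) for the field $\overline{K'}$, the class of $R$ in $\mathcal G_n(\overline{K'}(t_m))$ is constant. By Lemma 2 it equals $R'$. The symbol commutes with specialisation, so $\sigma_kR'=0$. The induction hypothesis now applies to $R'$.

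*Part 2.* By Theorem A, it suffices to show that $\mathcal L^f(K)\to\mathcal L^f(\overline K)=\mathcal G(\overline K)$ is injective. A nonzero element $\xi$ of least weight in the kernel has weight at least 2 and satisfies $\delta\xi=0$. Repeated use of (F3) gives $\xi\in\mathcal L^f(k)=\mathcal G(k)$.

However, $\mathcal G(k)\to\mathcal G(\overline K)$ is injective. For $m=1$, Lemma 2 gives a retraction $\mathcal G(k(X))\to\mathcal G(k)$ for every curve $X$ over $k$, and we pass to the colimit. The general case follows by induction on $m$. So $\xi=0$, a contradiction. ∎

## 5. Proof of Theorem D

We prove $\mathrm{Sp}_v\mathcal R_n(K)\subset\mathcal R_n(\kappa)$ by induction on $n$, for all $(K,v)$ at once. The case $n=1$ is trivial.

Let $n\ge2$, and let $R\in\mathcal A_n(K(t))$ satisfy $\delta R=0$ in $\Lambda^2\mathcal L^f(K(t))$. We must show that $\mathrm{Sp}_v(R(\infty)-R(0))\in\mathcal R_n(\kappa)$.

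Write $R$ as a combination of terms $\langle0,f\rangle$, where $f=\sum_jc_jt^j\ne0$ and $c_j\in K^n$. Let $v(c_j)$ be the least valuation of a coordinate of $c_j$. For real $\mu$, let $I_\mu(f)$ be the set of $j$ that minimise $v(c_j)+j\mu$.

Only finitely many $\mu$ give $|I_\mu(f)|>1$ for some term $f$, and they are rational. Replacing $K$ by a totally ramified extension $K(\pi^{1/N})$, we may assume that they are integers. This changes neither $\kappa$ nor specialisation in weight $n$. Choose an integer $M$ larger than all their absolute values. For every term $f$:

- $\min I_\mu(f)=\max I_{\mu+1}(f)$ for each integer $\mu$;
- $I_{-M}(f)$ consists of the highest exponent in $f$;
- $I_M(f)$ consists of the lowest exponent in $f$.

For an integer $\mu$, let $R_\mu\in\mathcal A_n(\kappa(\tau))$ be the specialisation of $R$ at the Gauss valuation in the variable $\tau=t/\pi^\mu$. By (F1) and induction, $\delta R_\mu=0$ in $\Lambda^2\mathcal L^f(\kappa(\tau))$. So $R_\mu(\infty)-R_\mu(0)\in\mathcal R_n(\kappa)$.

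The term $\langle0,f\rangle$ specialises to
$$\Big\langle0,\sum_{j\in I_\mu(f)}\overline{\pi^{-v(c_j)}c_j}\;\tau^j\Big\rangle.$$
Its values at $\tau=0$ and $\tau=\infty$ are $\mathrm{Sp}_v\langle0,c_j\rangle$, with $j=\min I_\mu(f)$ and $j=\max I_\mu(f)$ respectively. The sum over $\mu$ therefore telescopes:
$$\mathrm{Sp}_v\big(R(\infty)-R(0)\big)=\sum_{\mu=-M}^M\big(R_\mu(\infty)-R_\mu(0)\big)\in\mathcal R_n(\kappa).\qquad∎$$

## 6. Curves of arbitrary genus

In this section all fields have characteristic zero. Set $\mathcal R_1^c=0$ and $\mathcal L^c=\mathcal A/\mathcal R^c$. For $n\ge2$, let $\mathcal R_n^c(F)$ be spanned by the elements $R(p)-R(q)$, where:

- $X$ is a smooth projective geometrically irreducible curve over $F$, and $p,q\in X(F)$;
- $R\in\mathcal A_n(F(X))$, and $\delta R=0$ in $\Lambda^2\mathcal L^c(F(X))$.

By induction on weight, $\mathcal R\subset\mathcal R^c$, and field embeddings preserve $\mathcal R^c$.

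**Proposition 5.** *For all such $F$, $X$ and $p$, we have $\mathrm{Sp}_p\mathcal R_n^c(F(X))\subset\mathcal R_n^c(F)$.*

*Proof.* Weight 1 is trivial. Let $n\ge2$ and assume the statement in lower weights, over all fields.

We first show that, for an irreducible curve $C$ on a smooth irreducible surface $Z$ over $F$,
$$\mathrm{Sp}_C\mathcal R_m^c(F(Z))\subset\mathcal R_m^c(F(C))\qquad(m<n).\tag{9}$$
Choose $u\in\mathcal O_{Z,C}$ whose residue is transcendental over $F$. Then $C$ defines a closed point on the smooth projective curve over $F(u)$ with function field $F(Z)$. The residue field of this point is $L=F(C)$. After the étale base change to $L$, there is a canonical $L$-rational point above it. The connected component $X'$ through that point is geometrically irreducible. The map $\mathrm{Sp}_C$ is the composite $\mathcal A(F(Z))\to\mathcal A(L(X'))\to\mathcal A(L)$, so the induction hypothesis gives (9).

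Now take a generator $\rho=\beta(q)-\beta(q')$ of $\mathcal R_n^c(F(X))$, arising from a curve $Y$ over $F(X)$. Write $\beta$ as a combination of terms $\langle0,f_1,\dots,f_n\rangle$ with the $f_i$ not all zero. Each term depends only on the point $[f_1:\dots:f_n]$ of $\mathbb P^{n-1}$, and specialisation is reduction of that point.

By resolution of singularities and of indeterminacy, there is a smooth projective surface $Z\to X$, with generic fibre $Y$, on which each $[f_1:\dots:f_n]$ is a morphism. The surface $Z$ is geometrically irreducible over $F$. Thus $\beta$ has a value at every point of $Z$, compatibly with specialisation. The points $q,q'$ extend to sections $X\to Z$, and
$$\rho(p)=\beta(z)-\beta(z'),\qquad z=q(p),\quad z'=q'(p)\in Z(F).$$
By Bertini's theorem [KA], some smooth geometrically irreducible curve $C\subset Z$ over $F$ contains $z$ and $z'$. By (F1) and (9), the cobracket of $\mathrm{Sp}_C\beta$ vanishes in $\Lambda^2\mathcal L^c(F(C))$. Hence $\beta(z)-\beta(z')\in\mathcal R_n^c(F)$. ∎

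### Proof of Theorem E

By (F1) and Proposition 5, the cobracket of each generator of $\mathcal R^c(F)$ vanishes in $\Lambda^2\mathcal L^c(F)$. So $\mathcal L^c(F)$ is a Lie coalgebra. It is a quotient of $\mathcal G(F)$ by Lemma 3.

Let $k$ be algebraically closed. The symbol $\sigma_k$ factors through $\mathcal L^c(k(t))$, and by (1) its kernel there is the image of $\mathcal L^c(k)$. The map $\mathcal L^c(k)\to\mathcal L^c(k(t))$ is injective by Proposition 5. This gives (1) for $\mathcal L^c$, and (2) follows as in §4.

It remains to show that $\mathcal G(\overline{\mathbb Q})\to\mathcal L^c(\overline{\mathbb Q})$ is injective. The case of $\overline{\mathbb Q}(t)$ then follows by comparing the two sequences (1).

We use the standard regulator argument. Let $\wp:\mathcal A_n(\mathbb C)\to\mathbb R$ be Goncharov's real period, or Hodge correlator. For $R\in\mathcal A_n(\mathbb C(X))$ put $\wp_R(y)=\wp(R(y))$. The following facts are known for $n\ge2$.

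- **(P1)** The function $\wp\langle x\rangle$ is continuous on non-diagonal tuples [M, Theorem 11]. Hence $\wp_R$ is continuous on $X(\mathbb C)$.
- **(P2)** Suppose $\delta R=\sum a_i\wedge b_i$ with homogeneous factors. Outside a finite set, $d\wp_R=\sum\Phi_i(\wp_{a_i},\wp_{b_i})$, where each $\Phi_i$ is a bilinear differential operator depending only on the weights. This is the Maurer–Cartan equation of [G19].
- **(P3)** Let $F$ be a number field and $\xi\in\mathcal G_n(F)$. If $\delta\xi=0$ and $\wp(\iota\xi)=0$ for every embedding $\iota:F\to\mathbb C$, then $\xi=0$ [KRS2, Corollary C].

We show by induction on $n$ that $\wp$ kills $\mathcal R_n^c(\mathbb C)$. If $\delta R$ vanishes in $\Lambda^2\mathcal L^c(\mathbb C(X))$, we can write $\delta R=\sum a_i\wedge b_i$ with $a_i\in\mathcal R^c(\mathbb C(X))$. Proposition 5 and the induction hypothesis give $\wp_{a_i}=0$. By (P1) and (P2), $\wp_R$ is constant, as required.

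Suppose that $\xi$ is a nonzero element of least weight in the kernel of $\mathcal G(\overline{\mathbb Q})\to\mathcal L^c(\overline{\mathbb Q})$. It has weight at least 2 and satisfies $\delta\xi=0$. So it comes from an element with zero cobracket over some number field. All its periods vanish by the previous paragraph, contradicting (P3). ∎

## 7. The obstruction for other fields

In one variable, Theorem C needs no extension $E/K$, by Theorems A and B. Removing the extension in two or more variables would prove open cases of the Beilinson–Soulé conjecture.

**Proposition 6.** *Let $L=\overline{\mathbb Q}(t_1,\dots,t_m)$. If $\mathcal G_3(L(t))\to\mathcal L_3^f(L(t))$ is injective, then $K_4^{(2)}(E)=0$ for every finite extension $E/L$.*

*Proof.* By [KRS1, Theorem B], there is a natural exact sequence
$$K_4^{(2)}(F)\otimes F^\times\to K_5^{(3)}(F)\to H^1(\mathcal G(F))_3\to0.$$
We have $K_3^{(1)}=0$ for all fields, and $K_4(\overline{\mathbb Q})\otimes\mathbb Q=0$ by Borel's theorem. So (8) gives $K_4^{(2)}(L)=K_4^{(2)}(L(t))=0$. Hence $K_5^{(3)}(F)\cong H^1(\mathcal G(F))_3$ for $F=L$ and $F=L(t)$.

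Let $R\in\mathcal G_3(L(t))$ satisfy $\delta R=0$. By (F3) and the assumed injectivity, $R=R(0)$. Since $\mathcal G(L)\to\mathcal G(L(t))$ is injective by Lemma 2, $R(0)$ has zero cobracket over $L$. Thus $K_5^{(3)}(L)\to K_5^{(3)}(L(t))$ is surjective.

By (8), $K_4^{(2)}(L[t]/P)=0$ for every irreducible $P$. Every finite extension of $L$ has this form. ∎
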